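\documentclass[a4paper,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[2]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\A}{\mathcal{A}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Unique continuation for quasiminimizers in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small {\bf Abstract}.
Let $u$ be a nonconstant quasiminimizer of the $p$-energy in a planar
domain, where $1<p<\infty$. We show that $u-u(x)$ vanishes only to finite
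order at each point $x$, and that $\nabla u\ne0$ almost everywhere.
In particular, strong unique continuation holds for planar $p$-Laplace type
equations with measurable coefficients. Both statements follow from a Remez
inequality whose exponent is linear in the doubling index of $u$, which is
the optimal dependence. We also obtain a reverse H\"older inequality for
the gradient.}

\section{Introduction}

Throughout the paper, $1<p<\infty$ and $\Om\subset\R^2$ is a domain.
Given $Q\ge1$, we call $u\in W^{1,p}_{\rm loc}(\Om)$ a
\emph{$Q$-quasiminimizer} if
\begin{equation}\label{eq-qm}
  \int_{\phi\ne0}|\nabla u|^p\,dx\le Q\int_{\phi\ne0}|\nabla(u+\phi)|^p\,dx
\end{equation}
whenever $\phi\in W^{1,p}(\Om)$ has compact support in $\Om$.
The notion is due to Giaquinta and Giusti~\cite{GG}, who proved that such
functions have continuous representatives. We always use these.

The basic examples are the weak solutions of
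\begin{equation}\label{eq-A}
  \Div\A(x,\nabla u)=0,
\end{equation}
where $\A$ is a Carath\'eodory function such that
\begin{equation}\label{eq-struct}
  \A(x,\xi)\cdot\xi\ge\nu_1|\xi|^p \quad\text{and}\quad
  |\A(x,\xi)|\le\nu_2|\xi|^{p-1},\qquad 0<\nu_1\le\nu_2.
\end{equation}
Testing \eqref{eq-A} with $\phi$ and applying H\"older's inequality gives
\eqref{eq-qm} with $Q=(\nu_2/\nu_1)^p$.

The \emph{unique continuation problem} asks whether a nonconstant solution
can be constant in an open set. In its strong form, it asks whether a
nonzero solution can vanish to infinite order at a point.
In dimensions $n\ge3$ both can happen, see Miller~\cite{Miller} for $p=2$
and Martio~\cite{Martio} for $p=n$.
In the plane, when $p=2$, a solution of \eqref{eq-A} and its stream function
form a quasiregular mapping, and neither can happen, see e.g.\
Alessandrini--Magnanini~\cite{AM} and Schulz~\cite{Schulz}.
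For planar $p$-harmonic functions one uses instead that the complex gradient
is quasiregular, as shown by Bojarski--Iwaniec~\cite{BI} and
Manfredi~\cite{Manfredi}.
Alessandrini--Sigalotti~\cite{AS} treated anisotropic $p$-Laplace equations
with Lipschitz coefficients, and Guo--Kar~\cite{GK} gave quantitative
estimates for Lipschitz coefficients.
Granlund--Marola~\cite{GM} used topological arguments to obtain vanishing
results for planar solutions with finitely many nodal domains.

To our knowledge, the planar problem has remained open for $p\ne2$ and
measurable coefficients, already for
\begin{equation}\label{eq-sigma}
   \Div(\sigma(x)|\nabla u|^{p-2}\nabla u)=0,\qquad 0<\nu_1\le\sigma\le\nu_2.
\end{equation}
This equation cannot be differentiated, and the distortion of the mapping
formed by $u$ and its stream function degenerates with $|\nabla u|$.
For quasiminimizers there is no stream function at all, and we know of no
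answer even when $p=2$.
The following theorem settles the problem in all these cases.

\begin{thm}\label{thm-uc}
Let $u$ be a nonconstant quasiminimizer in a domain $\Om\subset\R^2$.
Then for each $x\in\Om$ there is $N<\infty$ such that
\[
   \sup_{B(x,\rho)}|u-u(x)|\ge\rho^N \quad\text{for all small }\rho>0.
\]
Moreover, $\nabla u\ne0$ a.e.\ in $\Om$, and hence every level set of $u$
has measure zero.
In particular, this is true for all nonconstant solutions of \eqref{eq-A}
under the assumptions~\eqref{eq-struct}.
\end{thm}

We deduce this from a quantitative result.
Here $|E|$ is the area of $E$, and $\lambda B$ is the disc concentric with
$B$ whose radius is $\lambda$ times that of $B$.
The letters $C$ and $c$ denote positive constants which depend only on $p$
and $Q$ and may change from line to line.

\begin{thm}\label{thm-remez}
Let $u$ be a $Q$-quasiminimizer in $\Om$, and let $B$ be a disc such that
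$4B\Subset\Om$ and $u\not\equiv0$ in $B$. Define the doubling index by
\[
   F=1+\log\frac{\sup_{4B}|u|}{\sup_B|u|}.
\]
Then for every disc $D\subset B$ and every measurable $E\subset D$ with
$|E|>0$,
\begin{equation}\label{eq-remez}
   \sup_D|u|\le\biggl(\frac{4|D|}{|E|}\biggr)^{CF}\sup_E|u|.
\end{equation}
Furthermore, at most $CF$ components of $\{x\in4B:u(x)\ne0\}$ meet $2B$.
\end{thm}

Thus $u$ behaves like a polynomial of degree $CF$.
Inequalities of this form were obtained by Logunov--Malinnikova~\cite{LM}
for linear equations with Lipschitz coefficients, in all dimensions.
In Section~\ref{sect-cons} we show that the linear dependence on $F$ is
optimal and that $C$ must depend on $Q$.

On an interval, quasiminimizers are the monotone functions whose derivatives
satisfy a reverse H\"older inequality, see Martio--Sbordone~\cite{MS}.
The same inequality turns out to hold in the plane, with one and the same
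disc on both sides.

\begin{thm}\label{thm-rh}
Let $u$ be a $Q$-quasiminimizer in $\Om$ which is nonconstant in a disc $B$
with $4B\Subset\Om$, and let $F'=1+\log(\osc_{4B}u/\osc_Bu)$.
Then for every disc $D$ with $2D\subset B$,
\begin{equation}\label{eq-rh}
  \biggl(\frac1{|D|}\int_D|\nabla u|^p\,dx\biggr)^{1/p}
  \le\frac{e^{CF'}}{|D|}\int_D|\nabla u|\,dx.
\end{equation}
\end{thm}

Our argument has some resemblance to the way in which Bj\"orn--Bj\"orn--Korte~\cite{BBK}
estimate minima of quasisuperminimizers.
They test each function separately against pointwise minima, keep track of
the sets of integration, and add the resulting inequalities with multipliers
which make the unwanted terms cancel.
We test the pieces of a single function over the components
of its superlevel and sublevel sets. Their number is not known in advance,
and bounding it is the main task.
Each test gives a lower bound for the area of a part of a slice
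$\{t\le|u|<2t\}$, see Section~\ref{sect-test}.
Adding over the components shows in Section~\ref{sect-upper} that small
slices allow only few components.
Adding over parallel strips shows in Section~\ref{sect-lower} that few
components force large slices.
In Section~\ref{sect-add} the two estimates are combined with multipliers
which make the sum over the levels telescope.

Several other ingredients are classical. The energy estimate in
Section~\ref{sect-test} is a Caccioppoli inequality of De Giorgi type, and
estimating oscillations on circles goes back to Lebesgue.
The argument in Section~\ref{sect-upper} is a version of the growth lemma of
Landis~\cite{Landis}.
Sign changes are related to the growth of planar harmonic functions in
Nazarov--Polterovich--Sodin~\cite{NPS}, and the maximum principle is combined
with planarity to prove unique continuation on graphs in
Bou-Rabee--Cooperman--Ganguly~\cite{BCG}.

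\section{Testing with truncations}
\label{sect-test}

In this section $u$ is a $Q$-quasiminimizer in $\Om$.
Note that the class of $Q$-quasiminimizers is preserved by similarities of
the plane and by the maps $u\mapsto au+b$. In particular, the lemmas below
also apply to $-u$.

\begin{lem}\label{lem-test}
Let $U\Subset\Om$ be a nonempty open set and let $\psi$ be a Lipschitz
function such that $u\le\psi$ on $\partial U$. Then
\begin{equation}\label{eq-test}
  \int_{U\cap\{u>\psi\}}|\nabla u|^p\,dx
  \le Q\int_{U\cap\{u>\psi\}}|\nabla\psi|^p\,dx.
\end{equation}
Moreover, the maximum principle $\max_{\overline U}u=\max_{\partial U}u$
holds.
\end{lem}

\begin{proof}
For $\eps>0$, let $\phi=-(u-\psi-\eps)_+$ in $U$ and $\phi=0$ elsewhere.
By continuity, $\phi$ has compact support in $U$, and so
$\phi\in W^{1,p}(\R^2)$. In $U$ we have $u+\phi=\min\{u,\psi+\eps\}$.
Inserting this into \eqref{eq-qm} and letting $\eps\to0$ gives
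\eqref{eq-test}.
If $\psi$ is the constant $\max_{\partial U}u$, then \eqref{eq-qm} shows that
$\nabla\phi=0$ a.e. Hence $\phi=0$, i.e.\ $u\le\psi+\eps$ in $U$.
\end{proof}

It is important that $U$ can be a single component of a superlevel set.
No information about the other components is then needed, however large $u$
may be in them.

\begin{lem}\label{lem-slice}
Let $B=B(z,2\rho)\Subset\Om$ and $a<b\le u(z)$. Let $G$ be the component of
$\{x\in B:u(x)>a\}$ containing $z$, and assume that
\[
   u\le a+6(b-a)\quad\text{in }G.
\]
Then the following are true\/\textup{:}
\begin{enumerate}
\item[\textup{(a)}] $|G|\ge c\rho^2$\textup{;}
\item[\textup{(b)}] if $G$ contains none of the circles $\partial B(z,s)$,
$\frac12\rho<s<\rho$, then
\[
   |\{x\in G:u(x)<b\}|\ge c\rho^2.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let
\[
   \psi(x)=a+6(b-a)\Bigl(\frac{|x-z|}{\rho}-1\Bigr)_+.
\]
Since $u=a$ on $B\cap\partial G$, and $\psi=a+6(b-a)$ on $\partial B$, we
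have $u\le\psi$ on $\partial G$. Also $u>a=\psi$ in $G\cap B(z,\rho)$.
Lemma~\ref{lem-test} with $U=G$ therefore yields
\begin{equation}\label{eq-energy}
   \int_{G\cap B(z,\rho)}|\nabla u|^p\,dx\le C(b-a)^p\rho^{2-p}.
\end{equation}

Let $S=\{x\in G\cap B(z,\rho):u(x)<b\}$, and let $T$ be the set of those
$s\in\bigl(\frac12\rho,\rho\bigr)$ for which
$\partial B(z,s)\not\subset G$. Fix $s\in T$.
The maximum principle in $G\cap B(z,s)$ provides a point in
$G\cap\partial B(z,s)$ where $u\ge b$. If we follow the circle from this
point, then $u=a$ when we first leave $G$.
Hence $S\cap\partial B(z,s)$ contains an open arc at whose end points $u$
takes the values $a$ and $b$.
As $u$ is absolutely continuous on almost every circle, integration over
$s\in T$, followed by H\"older's inequality and \eqref{eq-energy}, gives
\begin{equation}\label{eq-holder}
   (b-a)|T|\le\int_S|\nabla u|\,dx\le C(b-a)\rho^{2/p-1}|S|^{1-1/p},
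\end{equation}
where $|T|$ is the length of $T$.
If $|T|\ge\frac14\rho$, it follows that $|G|\ge|S|\ge c\rho^2$. This covers
(b), where $|T|=\frac12\rho$.
If $|T|<\frac14\rho$, then the circles contained in $G$ fill an area of at
least $\frac14\pi\rho^2$, and (a) holds in this case too.
\end{proof}

\section{An upper bound for the number of components}
\label{sect-upper}

In Sections~\ref{sect-upper}--\ref{sect-add} we write $B_r=B(0,r)$ and assume
that $u$ is a $Q$-quasiminimizer in $\Om\Supset B_4$, normalized so that
$\sup_{B_4}|u|=\frac12$. For $k=0,1,\ldots$, let $t_k=2^{-k}$,
\[
  Z_k=\{x\in B_4:|u(x)|<t_k\}
  \quad\text{and}\quad S_k=Z_k\setminus Z_{k+1}.
\]
The slices $S_k$ are pairwise disjoint. For $2\le r<4$ we put
\[
  A_k(r)=|Z_k\cap B_r| \quad\text{and}\quad
  a_k(r)=|S_k\cap B_r|=A_k(r)-A_{k+1}(r).
\]
Finally, let $n_k(r)$ be the number of those components of
$\{x\in B_4:|u(x)|>t_{k+1}\}$ which contain a point of $B_r$ where
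$|u|\ge t_k$. It is nondecreasing in $r$, and it is finite because the
components form an open cover of the compact set
$\overline B_r\cap\{|u|\ge t_k\}$.

\begin{prop}\label{prop-upper}
If $2\le r<r'<4$ and $k\ge0$, then
\begin{equation}\label{eq-upper}
   (r'-r)\,n_k(r)^{1/2}\le C\sum_{j=0}^k a_j(r')^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
Let $V$ be one of the components counted by $n_k(r)$. Replacing $u$ by $-u$
if necessary, we may assume that $u>0$ in $V$. Write
$a_j^V=|V\cap S_j\cap B_{r'}|$. We shall show that
\begin{equation}\label{eq-one-comp}
   r'-r\le C\sum_{j=0}^k(a_j^V)^{1/2}.
\end{equation}

Say that $z\in V\cap B_{r'}$ has \emph{level} $j$ if $t_j\le u(z)<t_{j-1}$.
Assume that $z$ has level $j$, where $1\le j\le k$. The set
$L=\{x\in V:u(x)\ge t_{j-1}\}$ is relatively closed in $B_4$, since
$u=t_{k+1}$ on $B_4\cap\partial V$. Thus
\[
   d(z):=\min\{r'-|z|,\dist(z,L)\}>0,
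\]
where $\dist(z,\varnothing)=\infty$.
Let $G$ be the component of $B(z,d(z))\cap\{u>t_{j+1}\}$ containing $z$.
Then $G\subset V\cap B_{r'}$ and $t_{j+1}<u<t_{j-1}$ in $G$.
Lemma~\ref{lem-slice}\,(a), with $a=t_{j+1}$ and $b=t_j$, shows that
\begin{equation}\label{eq-step}
   d(z)^2\le C|G|\le C(a_j^V+a_{j-1}^V).
\end{equation}

By the choice of $V$, there is $z_1\in V\cap B_r$ whose level is between $1$
and $k$. Suppose that $z_i$ has been chosen. If $d(z_i)=r'-|z_i|$, we stop.
Otherwise there is $z_{i+1}\in V\cap B_{r'}$ with $|z_{i+1}-z_i|=d(z_i)$
whose level is strictly smaller than that of $z_i$.
All levels are at least $1$, so the process stops. At that stage the triangle
inequality gives $r'\le|z_1|+\sum_id(z_i)$. Since the points have different
levels, \eqref{eq-one-comp} follows from \eqref{eq-step}.

We now add \eqref{eq-one-comp} over the $n_k(r)$ components. They are
pairwise disjoint, so $\sum_Va_j^V\le a_j(r')$, and the Cauchy--Schwarz
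inequality yields
\[
   (r'-r)\,n_k(r)\le C\sum_{j=0}^k\bigl(n_k(r)\,a_j(r')\bigr)^{1/2}.
   \qedhere
\]
\end{proof}

\section{A lower bound for the area of the slices}
\label{sect-lower}

Our next aim is an estimate in the opposite direction.
We first prove it near a disc which lies in $Z_k$ and touches its boundary.

\begin{lem}\label{lem-local}
Let $k\ge1$ and $2\le r<4$. Let $\Delta$ be a disc of radius $\rho$ such that
$2\Delta\subset B_r$ and $\Delta\subset Z_k$, and assume that $|u(z)|=t_k$
for some $z\in\partial\Delta$. Then
\[
   |S_k\cap2\Delta|\ge\frac{c\rho^2}{n_{k-1}(r)+1}.
\]
\end{lem}

\begin{proof}
Write $\tau=t_k$ and $n=n_{k-1}(r)$.

\smallskip\noindent
\emph{Step 1. Choice of strips.}
For $0<\eps<\tau$, consider the component of
$B\bigl(z,\frac18\rho\bigr)\cap\{|u|>\tau-\eps\}$ containing $z$.
By the maximum principle, its closure meets
$\partial B\bigl(z,\frac18\rho\bigr)$. These closures are compact and
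connected, and they decrease as $\eps\to0$. Their intersection is therefore a
continuum
\[
   \Gamma\subset\overline{B\bigl(z,\tfrac18\rho\bigr)}\cap\{|u|\ge\tau\},
\]
which contains $z$ and a point $z'$ with $|z'-z|=\frac18\rho$.

For the rest of the proof we use Cartesian coordinates with the origin at the
centre of $\Delta$, in which
$z=\bigl(\frac{\sqrt3}2\rho,\pm\frac12\rho\bigr)$.
There are two such positively oriented systems, and their second axes make
the angle $\pi/3$. In at least one of them the second coordinates of $z$ and
$z'$ differ by at least $\frac12|z'-z|$, and we choose that one.
The projection of $\Gamma$ to the second axis then contains an interval
$J\subset\bigl[-\frac58\rho,\frac58\rho\bigr]$ of length $\frac1{16}\rho$.
Note also that $x_1>0$ and $|x|\le\frac98\rho$ on $\Gamma$.

Let $m=8n+4$ and $\de=\rho/(320m)$. Divide $J$ into $m$ intervals of length
$20\de$, with midpoints $s_1<\dots<s_m$. The strips
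\[
   \Sigma_i=\{x:|x_2-s_i|<10\de\},\quad i=1,\dots,m,
\]
are pairwise disjoint.
Let $h_i$ be the smallest $h\ge0$ for which the closed disc with centre
$(h,s_i)$ and radius $\de$ meets $\{|u|\ge\tau\}$, and put $w_i=(h_i,s_i)$.
Since the line $x_2=s_i$ meets $\Gamma$, such an $h$ exists and
$|w_i|\le\frac98\rho$. Since $\Delta\subset Z_k$, we have $h_i>\frac12\rho$.
In particular,
\begin{equation}\label{eq-incl}
   B(w_i,9\de)\subset\Sigma_i\cap2\Delta\cap\{x:x_1>0\}.
\end{equation}
By construction, $|u|<\tau$ in $B(w_i,\de)$ and on the segment from $(0,s_i)$
to $w_i$, and there is $P_i\in\partial B(w_i,\de)$ with $u(P_i)=\eps_i\tau$,
where $\eps_i=\pm1$.

\smallskip\noindent
\emph{Step 2. Testing in each strip.}
If $|u|\ge\frac12\tau$ throughout $B(w_i,\de)$, then this disc lies in $S_k$,
and so
\begin{equation}\label{eq-good}
   |S_k\cap\Sigma_i\cap2\Delta|\ge c\de^2.
\end{equation}
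Otherwise choose $y_i\in B(w_i,\de)$ with $|u(y_i)|<\frac12\tau$, and let
$G_i$ be the component of $B(y_i,8\de)\cap\{\eps_iu<\tau\}$ containing $y_i$.
A circle $\partial B(y_i,s)$ with $2\de<s<4\de$ surrounds $P_i$. By the
maximum principle it is therefore not contained in $G_i$.
If $\eps_iu\ge-2\tau$ in $G_i$, we can thus apply
Lemma~\ref{lem-slice}\,(b) to $-\eps_iu$ in $B(y_i,8\de)$, with $a=-\tau$ and
$b=-\frac12\tau$. This gives
\[
   \bigl|\bigl\{x\in G_i:\tfrac12\tau<\eps_iu(x)<\tau\bigr\}\bigr|\ge c\de^2,
\]
and \eqref{eq-good} holds again, by \eqref{eq-incl}.

In the remaining case we call $i$ \emph{bad}. There is then a point
$Y_i\in G_i$ with $\eps_iu(Y_i)<-2\tau$.
Going from $(0,s_i)$ to $w_i$, then to $y_i$, and then within $G_i$ to $Y_i$,
we obtain a polygonal path
\[
   \alpha_i\subset\Sigma_i\cap2\Delta\cap\{x:x_1\ge0\}
   \quad\text{on which }\eps_iu<\tau.
\]

\smallskip\noindent
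\emph{Step 3. There are at most $4n+2$ bad indices.}
Let $i_1<\dots<i_q$ be the bad indices with $\eps_i=1$. We claim that
$Y_{i_2},Y_{i_4},Y_{i_6},\dots$ belong to different components of
$B_4\cap\{|u|>\tau\}$.

Suppose that two of them, $Y_i$ and $Y_{i'}$ with $i<i'$, belong to the same
component. They can then be joined by a polygonal path $\gamma\subset B_4$ on
which $u<-\tau$. Let $\beta\subset\Delta$ be the segment between $(0,s_i)$
and $(0,s_{i'})$. The paths $\alpha_i$, $\gamma$, $\alpha_{i'}$ and $\beta$
form a closed polygonal path $\omega\subset B_4$, and $u<\tau$ on $\omega$.
The bounded components of $\R^2\setminus\omega$ lie in the convex hull of
$\omega$, which is a compact subset of $B_4$. By the maximum principle,
$u<\tau$ in these components.

Let $l=i_1$ and choose $j\in\{i_1,\dots,i_q\}$ with $i<j<i'$.
Since $u(P_j)=u(P_l)=\tau$, both points lie in the unbounded component of
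$\R^2\setminus\omega$. Hence $\omega$ has winding number zero about both of
them. On the other hand, consider the polygonal path with successive vertices
\[
   P_j,\quad w_j,\quad(-\de,s_j),\quad(-\de,s_l),\quad w_l,\quad P_l.
\]
We have $|u|\le\tau$ on this path, so it does not meet $\gamma$. Its part in
$\{x:x_1\ge0\}$ lies in $\Sigma_j\cup\Sigma_l$, so it meets neither
$\alpha_i$ nor $\alpha_{i'}$. As $s_l<s_i<s_j<s_{i'}$, it meets $\beta$
exactly once, at the interior point $(0,s_j)$, where it crosses $\beta$
transversally. The winding numbers of $\omega$ about $P_j$ and $P_l$
therefore differ by one. This contradiction proves the claim.

Each $Y_i$ lies in $B_r$ and satisfies $|u(Y_i)|>t_{k-1}$. The components in
the claim are thus among those counted by $n=n_{k-1}(r)$, and so $q\le2n+1$.
The same argument, applied to $-u$, bounds the number of bad indices with
$\eps_i=-1$.

\smallskip
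Consequently \eqref{eq-good} holds for at least $\frac12m$ indices. Adding
these inequalities gives $|S_k\cap2\Delta|\ge cm\de^2\ge c\rho^2/(n+1)$.
\end{proof}

\begin{prop}\label{prop-lower}
Let $k\ge1$ and $2\le r<4$, and let $D\subset B_r$ be a disc such that
$\sup_{\frac12D}|u|\ge t_k$. Then
\begin{equation}\label{eq-lower}
   |Z_k\cap D|\le C\bigl(n_{k-1}(r)+1\bigr)|S_k\cap D|.
\end{equation}
\end{prop}

\begin{proof}
Let $R$ be the radius of $D$, and choose $z_0$ in the closure of $\frac12D$
with $|u(z_0)|\ge t_k$. For $x\in Z_k\cap D$ and $0<\lambda\le1$, let
\[
   \Delta_{x,\lambda}
   =B\bigl(x+\lambda(z_0-x),\tfrac16\lambda|z_0-x|\bigr).
\]
By convexity, the centre of this disc has distance at least
$\frac12\lambda R$ from $\partial D$, while its radius is less than
$\frac14\lambda R$. Hence $2\Delta_{x,\lambda}\subset D$.
Also $x\in7\Delta_{x,\lambda}$.

The closure of $\Delta_{x,\lambda}$ lies in the open set $Z_k$ when $\lambda$
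is small, but not when $\lambda=1$. Let $\Delta_x$ be the disc corresponding
to the smallest $\lambda$ for which the closure is not contained in $Z_k$.
Then $\Delta_x$ satisfies the assumptions of Lemma~\ref{lem-local}.

The discs $7\Delta_x$ cover $Z_k\cap D$. By the $5r$-covering lemma, there
are points $x^1,x^2,\dots$ such that the discs $7\Delta_{x^i}$ are pairwise
disjoint and the discs $35\Delta_{x^i}$ cover $Z_k\cap D$. Thus
\[
  |Z_k\cap D|\le35^2\sum_i|\Delta_{x^i}|
  \le C\bigl(n_{k-1}(r)+1\bigr)\sum_i|S_k\cap2\Delta_{x^i}|,
\]
and the last sum is at most $|S_k\cap D|$.
\end{proof}

\section{Adding up the estimates}
\label{sect-add}

Assume now also that $u\not\equiv0$ in $B_1$, and let $K\ge1$ be the smallest
integer such that $t_K\le\sup_{B_1}|u|$. Note that $K\le2F$, where $F$ is the
doubling index of $u$ for $B=B_1$.
Proposition~\ref{prop-lower} with $D=B_r$ reads
\begin{equation}\label{eq-Aa}
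   A_k(r)\le C\bigl(n_{k-1}(r)+1\bigr)a_k(r)
   \quad\text{for }k\ge K\text{ and }2\le r<4.
\end{equation}
Together with \eqref{eq-upper}, this gives a bound for the number of
components which does not depend on the level.

\begin{prop}\label{prop-count}
It is true that $n_k(2)\le CK$ for all $k\ge0$.
\end{prop}

\begin{proof}
We begin with a rough estimate. Since $\sum_ja_j\bigl(\frac72\bigr)\le|B_4|$,
Proposition~\ref{prop-upper} and the Cauchy--Schwarz inequality give
$n_k(3)\le C(k+1)$. By \eqref{eq-Aa}, there is therefore
$\theta=\theta(p,Q)\in(0,1)$ such that
\[
   A_{k+1}(3)=A_k(3)-a_k(3)\le\Bigl(1-\frac\theta k\Bigr)A_k(3)
   \quad\text{for }k\ge K.
\]
Iterating this, we obtain
\begin{equation}\label{eq-rough}
   A_m(3)\le|B_3|\Bigl(\frac Km\Bigr)^{\theta}\quad\text{for }m\ge K.
\end{equation}

Next, fix an integer $l\ge K$ and let
\[
   N(r)=1+\max_{0\le k\le l}n_k(r),\qquad
   \kappa=2+\frac2\theta\qquad\text{and}\qquad
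   \Phi=\sup_{2\le r<3}(3-r)^\kappa N(r).
\]
Then $\Phi\le N(3)<\infty$. Choose $r\in[2,3)$ such that
$(3-r)^\kappa N(r)\ge\frac12\Phi$, and put $\de=\frac12(3-r)$ and $r'=r+\de$.
As $3-r'=\de$, we have
\begin{equation}\label{eq-NN}
   N(r')\le\de^{-\kappa}\Phi\le2^{\kappa+1}N(r).
\end{equation}

Write $a_j=a_j(r')$ and $A_j=A_j(r')$. If $K\le j\le l$ and $A_j>0$, then
\eqref{eq-Aa} shows that $A_j^{1/2}\le CN(r')^{1/2}a_j^{1/2}$.
We multiply this inequality by $(a_j/A_j)^{1/2}$ and use that
$a_j=A_j-A_{j+1}$. This gives
\[
   a_j^{1/2}\le CN(r')^{1/2}\,\frac{A_j-A_{j+1}}{A_j^{1/2}}
   \le2CN(r')^{1/2}\bigl(A_j^{1/2}-A_{j+1}^{1/2}\bigr).
\]
The resulting estimate for $a_j^{1/2}$ is trivially true if $A_j=0$.
Let $m\ge K$ be an integer. When we add these inequalities for $m\le j\le l$,
the right-hand side telescopes. For $j<m$ we use the Cauchy--Schwarz
inequality. Hence
\[
   \sum_{j=0}^la_j^{1/2}\le Cm^{1/2}+CN(r')^{1/2}A_m^{1/2}.
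\]
Inserting this into \eqref{eq-upper}, and using \eqref{eq-rough} and
\eqref{eq-NN}, we find $C_1=C_1(p,Q)\ge1$ such that
\[
   \de^2N(r)\le C_1m+C_1\Bigl(\frac Km\Bigr)^\theta N(r)
   \quad\text{for all integers }m\ge K.
\]
Now choose $m=\lceil K(2C_1/\de^2)^{1/\theta}\rceil$. The last term is then
at most $\frac12\de^2N(r)$ and can be subtracted from the left-hand side,
leaving
\[
   N(r)\le\frac{2C_1m}{\de^2}\le CK\de^{-\kappa}.
\]
It follows that $N(2)\le\Phi\le2(2\de)^\kappa N(r)\le CK$. Since $l$ was
arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-remez}]
After a similarity and a multiplication of $u$ by a constant, we may assume
that $B=B_1$ and $\sup_{B_4}|u|=\frac12$.
We may also assume that $\sup_D|u|>0$.
Let $k_0\ge1$ be the smallest integer such that $t_{k_0}\le\sup_D|u|$.
Since $2D\subset B_2$, Propositions~\ref{prop-lower} and~\ref{prop-count}
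provide $c_0=c_0(p,Q)\in(0,1)$ such that
\[
   |S_k\cap2D|\ge\frac{c_0}K|Z_k\cap2D|\quad\text{for }k\ge k_0.
\]
As $Z_{k+1}=Z_k\setminus S_k$, it follows by iteration that
\[
   |Z_k\cap2D|\le4|D|e^{-c_0(k-k_0)/K}\quad\text{for }k\ge k_0.
\]
Let $k$ be the smallest integer such that $k-k_0>(K/c_0)\log(4|D|/|E|)$.
Then $|Z_k\cap2D|<|E|$, so $E$ contains a point where $|u|\ge t_k$. Therefore
\[
   \sup_D|u|\le2t_{k_0}=2^{k-k_0+1}t_k
   \le4\biggl(\frac{4|D|}{|E|}\biggr)^{K/c_0}\sup_E|u|.
\]
This implies \eqref{eq-remez}, because $4|D|/|E|\ge4$ and $1\le K\le2F$.

Finally, take finitely many points of $B_2$ which belong to different
components of $\{x\in B_4:u(x)\ne0\}$. If $k$ is large, then $|u|\ge t_k$ at
all of them, and they belong to different components of
$\{x\in B_4:|u(x)|>t_{k+1}\}$. Their number is thus at most
$n_k(2)\le CF$.
\end{proof}

\section{Consequences and examples}
\label{sect-cons}

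We now drop the normalization and prove the remaining results from the
introduction.

\begin{proof}[Proof of Theorem~\ref{thm-rh}]
Let $D=B(z,\rho)$ and $v=u-u(z)$. Since $z\in B$, we have
$\sup_{4B}|v|\le\osc_{4B}u$ and $\sup_B|v|\ge\frac12\osc_Bu$. The doubling
index of $v$ is therefore at most $2F'$. Theorem~\ref{thm-remez}, applied to
the disc $2D$ and its subset $\frac12D$, gives
\begin{equation}\label{eq-doubling}
   \osc_{2D}u\le2\sup_{2D}|v|\le e^{CF'}\sup_{\frac12D}|v|
   \le e^{CF'}\osc_{\frac12D}u.
\end{equation}
Next, use Lemma~\ref{lem-test} with $U=2D$ and
\[
   \psi(x)=\inf_{2D}u+\Bigl(\frac{|x-z|}\rho-1\Bigr)_+\osc_{2D}u.
\]
As $\nabla u=0$ a.e.\ in the set where $u=\inf_{2D}u$, this yields
\begin{equation}\label{eq-cacc}
   \biggl(\frac1{|D|}\int_D|\nabla u|^p\,dx\biggr)^{1/p}
   \le\frac C\rho\osc_{2D}u.
\end{equation}
By the maximum principle, $\osc_{\frac12D}u$ is at most the oscillation of
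$u$ on $\partial B(z,s)$ when $\frac12\rho<s<\rho$. For almost every such
$s$, it is thus at most the integral of $|\nabla u|$ over this circle.
Integrating over $s$, we get
\begin{equation}\label{eq-leb}
   \osc_{\frac12D}u\le\frac2\rho\int_D|\nabla u|\,dx.
\end{equation}
Combining \eqref{eq-doubling}--\eqref{eq-leb} proves \eqref{eq-rh}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-uc}]
We first show that $u$ is not constant in any disc. Suppose that the interior
$U$ of a level set $\{u=b\}$ is nonempty. Let $x\in\Om\cap\overline U$, and
let $B$ be a disc centred at $x$ with $4B\Subset\Om$. If $u\not\equiv b$ in
$B$, then \eqref{eq-remez}, applied to $u-b$ with $D=B$ and $E=B\cap U$,
gives a contradiction. Hence $x\in U$. As $\Om$ is connected, $U=\Om$, which
is impossible since $u$ is nonconstant.

Now let $x\in\Om$ and let $B=B(x,R)$ satisfy $4B\Subset\Om$. The function
$v=u-u(x)$ has a finite doubling index $F$, and \eqref{eq-remez} shows that
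\[
   \sup_{B(x,\rho)}|v|\ge\Bigl(\frac\rho{2R}\Bigr)^{2CF}\sup_B|v|
   \quad\text{for }0<\rho<R.
\]
This proves the first assertion, with any $N>2CF$.

If $2D\subset B$, then $\int_D|\nabla u|\,dx>0$ by the first paragraph.
H\"older's inequality and \eqref{eq-rh} therefore imply that
\[
   |\{y\in D:\nabla u(y)\ne0\}|\ge e^{-CF'p/(p-1)}|D|.
\]
Thus the set $\{\nabla u=0\}$ has no density points in $B$, and so its
intersection with $B$ has measure zero. Countably many such discs cover
$\Om$. The statement about level sets follows, because $\nabla u=0$ a.e.\ on
each of them.
\end{proof}

When $E$ is a disc, the following consequence is a three circles theorem.

\begin{cor}
Let $u$ be a $Q$-quasiminimizer in $\Om\Supset4B$, and let $E\subset B$ be
measurable with $|E|>0$. Then
\[
   \sup_B|u|\le e\Bigl(\sup_E|u|\Bigr)^{\vartheta}
   \Bigl(\sup_{4B}|u|\Bigr)^{1-\vartheta},
   \quad\text{where }\frac1\vartheta=1+C\log\frac{4|B|}{|E|}.
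\]
\end{cor}

\begin{proof}
We may assume that $u\not\equiv0$ in $B$. Take logarithms in
\eqref{eq-remez} with $D=B$, insert the definition of $F$ and solve for
$\log\sup_B|u|$.
\end{proof}

Guo--Kar--Salo~\cite{GKS} showed that two ordered Lipschitz coefficients in
the planar equation \eqref{eq-sigma} coincide if they give the same boundary
measurements. Theorem~\ref{thm-uc} removes the regularity assumption.

\begin{cor}
Assume that $\Om$ is bounded, and let $\sigma_1\ge\sigma_2$ be measurable
functions with values in $[\nu_1,\nu_2]$. Let $u_j\in W^{1,p}(\Om)$ be
nonconstant solutions of \eqref{eq-sigma} with $\sigma=\sigma_j$, $j=1,2$,
such that $u_1-u_2\in W^{1,p}_0(\Om)$. If
\[
   \int_\Om\sigma_1|\nabla u_1|^p\,dx=\int_\Om\sigma_2|\nabla u_2|^p\,dx,
\]
then $\sigma_1=\sigma_2$ a.e.
\end{cor}

\begin{proof}
Since $u_2$ minimizes its energy, the right-hand side is at most
$\int_\Om\sigma_2|\nabla u_1|^p\,dx$. Hence
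$(\sigma_1-\sigma_2)|\nabla u_1|^p=0$ a.e., while $\nabla u_1\ne0$ a.e.\ by
Theorem~\ref{thm-uc}.
\end{proof}

\begin{remark}
Sections~\ref{sect-upper}--\ref{sect-add} use only continuity, the maximum
principle and Lemma~\ref{lem-slice}. Theorem~\ref{thm-remez} therefore
remains true for continuous quasiminimizers of $\int|\nabla u|^pw\,dx$, where
$w$ is a Muckenhoupt $A_p$ weight, with $C$ depending also on the $A_p$
constant. Indeed, Lemma~\ref{lem-test} is proved as before. With
$w'=w^{1/(1-p)}$, the estimate \eqref{eq-holder} becomes
\[
   \rho|T|\le C\biggl(\int_Sw'\,dx\biggr)^{1-1/p}
   \biggl(\int_Bw\,dx\biggr)^{1/p}.
\]
If $|T|\ge\frac14\rho$, then the $A_p$ condition gives
$\int_Sw'\,dx\ge c\int_Bw'\,dx$. Since $w'$ is an $A_\infty$ weight, this
implies that $|S|\ge c|B|$, see~\cite[Chapter~15]{HKM}.
\end{remark}

We end with two examples which show what cannot be improved.

\begin{example}
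There are nonzero $p$-harmonic functions in $\R^2$ which are positively
homogeneous of arbitrarily large degree $\lambda$. For $p=2$ one can take
harmonic polynomials, and for other $p$ we refer to Aronsson~\cite{Aronsson}
and Iwaniec--Manfredi~\cite{IM}.
If $B=B(0,1)$ and $E=B(0,\rho)$, $\rho<1$, then
\[
   F=1+\lambda\log4\quad\text{and}\quad
   \sup_B|u|=\biggl(\frac{|B|}{|E|}\biggr)^{\lambda/2}\sup_E|u|.
\]
Letting $\rho\to0$, we see that the exponent $CF$ in \eqref{eq-remez} cannot
be replaced by $o(F)$, even for $Q=1$.
\end{example}

\begin{example}
Let $\alpha>1$ and $0<\eps<1$, and define $f:\R\to\R$ by
\[
   f(0)=0\quad\text{and}\quad f'(s)=\min\{|s|/\eps,1\}^{\alpha-1}.
\]
On $(0,\eps)$ this is a multiple of the power-type quasiminimizer $s^\alpha$
used in \cite[Section~3]{BBK}.
On at least a quarter of any bounded interval $I$ we have
$|s|\ge\frac12\sup_I|s|$, and hence $f'\ge2^{1-\alpha}\sup_If'$.
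The supremum of $f'$ over $I$ is thus at most $2^{\alpha+1}$ times its mean
value. Applying this and Jensen's inequality on each component of
$\{\phi\ne0\}$ shows that $f$ is a $Q$-quasiminimizer on $\R$, with
$Q=2^{p(\alpha+1)}$. By Fubini's theorem, $u(x)=f(x_1)$ is a
$Q$-quasiminimizer in $\R^2$.

The doubling index of $u$ for $B=B(0,1)$ tends to $1+\log4$ as $\eps\to0$,
whereas $u$ vanishes to order $\alpha$ at the origin. As $\alpha$ is
arbitrary, the constant $C$ in \eqref{eq-remez} must depend on $Q$.
Moreover, $\nabla u$ vanishes on a whole line. So, although the critical set
of a nonconstant planar quasiminimizer has measure zero, it need not be
discrete, as it is for $p$-harmonic functions.
\end{example}

\begin{thebibliography}{99}

\bibitem{AM} {\sc Alessandrini, G.} and {\sc Magnanini, R.},
Elliptic equations in divergence form, geometric critical points of
solutions, and Stekloff eigenfunctions,
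\emph{SIAM J. Math. Anal.} {\bf 25} (1994), 1259--1268.

\bibitem{AS} {\sc Alessandrini, G.} and {\sc Sigalotti, M.},
Geometric properties of solutions to the anisotropic $p$-Laplace equation in
dimension two,
\emph{Ann. Acad. Sci. Fenn. Math.} {\bf 26} (2001), 249--266.

\bibitem{Aronsson} {\sc Aronsson, G.},
Construction of singular solutions to the $p$-harmonic equation and its limit
equation for $p=\infty$,
\emph{Manuscripta Math.} {\bf 56} (1986), 135--158.

\bibitem{BBK} {\sc Bj\"orn, A.}, {\sc Bj\"orn, J.} and {\sc Korte, R.},
Minima of quasisuperminimizers, {\tt arXiv:1505.04899}, 2015.

\bibitem{BI} {\sc Bojarski, B.} and {\sc Iwaniec, T.},
$p$-harmonic equation and quasiregular mappings, in
\emph{Partial Differential Equations}, Banach Center Publ. {\bf 19},
pp. 25--38, PWN, Warsaw, 1987.

\bibitem{BCG} {\sc Bou-Rabee, A.}, {\sc Cooperman, W.} and {\sc Ganguly, S.},
Unique continuation on planar graphs, \emph{Preprint}, 2023.

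\bibitem{GG} {\sc Giaquinta, M.} and {\sc Giusti, E.}, Quasi-minima,
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 1} (1984), 79--107.

\bibitem{GM} {\sc Granlund, S.} and {\sc Marola, N.},
Vanishing properties of sign changing solutions to $p$-Laplace type equations
in the plane, \emph{Preprint}.

\bibitem{GK} {\sc Guo, C.-Y.} and {\sc Kar, M.},
Quantitative uniqueness estimates for $p$-Laplace type equations in the
plane, \emph{Nonlinear Anal.} {\bf 143} (2016), 19--44.

\bibitem{GKS} {\sc Guo, C.-Y.}, {\sc Kar, M.} and {\sc Salo, M.},
Inverse problems for $p$-Laplace type equations under monotonicity
assumptions,
\emph{Rend. Istit. Mat. Univ. Trieste} {\bf 48} (2016), 79--99.

\bibitem{HKM} {\sc Heinonen, J.}, {\sc Kilpel\"ainen, T.} and
{\sc Martio, O.},
\emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}, 2nd ed.,
Dover, Mineola, NY, 2006.

\bibitem{IM} {\sc Iwaniec, T.} and {\sc Manfredi, J. J.},
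Regularity of $p$-harmonic functions on the plane,
\emph{Rev. Mat. Iberoam.} {\bf 5} (1989), 1--19.

\bibitem{Landis} {\sc Landis, E. M.},
Some problems of the qualitative theory of second order elliptic equations
(case of several independent variables),
\emph{Russian Math. Surveys} {\bf 18} (1963), 1--62.

\bibitem{LM} {\sc Logunov, A.} and {\sc Malinnikova, E.},
Quantitative propagation of smallness for solutions of elliptic equations, in
\emph{Proceedings of the International Congress of Mathematicians
\textup{(}Rio de Janeiro, 2018\/\textup{)}}, vol. III,
World Scientific, Hackensack, NJ, 2018.

\bibitem{Manfredi} {\sc Manfredi, J. J.},
$p$-harmonic functions in the plane,
\emph{Proc. Amer. Math. Soc.} {\bf 103} (1988), 473--479.

\bibitem{Martio} {\sc Martio, O.}, Counterexamples for unique continuation,
\emph{Manuscripta Math.} {\bf 60} (1988), 21--47.

\bibitem{MS} {\sc Martio, O.} and {\sc Sbordone, C.},
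Quasiminimizers in one dimension: integrability of the derivative, inverse
function and obstacle problems,
\emph{Ann. Mat. Pura Appl.} {\bf 186} (2007), 579--590.

\bibitem{Miller} {\sc Miller, K.},
Nonunique continuation for uniformly parabolic and elliptic equations in
self-adjoint divergence form with H\"older continuous coefficients,
\emph{Arch. Ration. Mech. Anal.} {\bf 54} (1974), 105--117.

\bibitem{NPS} {\sc Nazarov, F.}, {\sc Polterovich, L.} and {\sc Sodin, M.},
Sign and area in nodal geometry of Laplace eigenfunctions,
\emph{Amer. J. Math.} {\bf 127} (2005), 879--910.

\bibitem{Schulz} {\sc Schulz, F.},
On the unique continuation property of elliptic divergence form equations in
the plane, \emph{Math. Z.} {\bf 228} (1998), 201--206.

\end{thebibliography}

\end{document}
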